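\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{prp}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zl}{\mathbb{Z}_{\ell}}
\newcommand{\Ql}{\mathbb{Q}_{\ell}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}

\begin{document}
\title[One-cycles on K3 fibrations]{The integral Tate conjecture for one-cycles on K3 fibrations with enough vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
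Let $X$ be a smooth projective threefold over a finite field of odd characteristic $p$, fibered in K3 surfaces over a curve, and let $\ell\neq p$. Under a condition on the vanishing cycles, we show that every class in $H^4(X,\Zl(2))$ that vanishes on the fibers is a $\Zl$-linear combination of curves. For Lefschetz fibrations satisfying the condition, this proves the strong integral Tate conjecture for one-cycles whenever $\ell\geq 5$ or the fibration has a section. The result assumes no conjecture and requires no extension of the ground field. It applies to all Lefschetz hypersurfaces of bidegree $(d,4)$ in $\PP^1\times\PP^3$, among which are Calabi-Yau threefolds and threefolds of Kodaira dimension one.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a finite field of odd characteristic $p$, and let $\ell\neq p$ be a prime. Our main result is:

\begin{introthm}\label{thm:main}
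Let $f:X\to B$ be a Lefschetz K3 fibration over $k$ with enough vanishing cycles at $\ell$. Then the cokernel of the cycle class map
\[
\cl:\CH_1(X)\otimes\Zl\to H^4\bigl(X,\Zl(2)\bigr)
\]
is cyclic, of order dividing the index of $f$. In particular, $\cl$ is surjective if $\ell\geq 5$, or if $f$ has a section.
\end{introthm}

A \textbf{K3 fibration} is a map from a smooth projective threefold to a smooth projective curve, both geometrically connected, whose generic fiber is a K3 surface. A geometric fiber is \textbf{nodal} if its only singularity is one ordinary double point, and $f$ is \textbf{Lefschetz} if all its singular geometric fibers are nodal. The \textbf{index} $i(f)$ is the greatest common divisor of the degrees of the closed points of the generic fiber. It divides $c_2=24$.

The vanishing cycles of the nodal fibers span a sub-lattice $T$ of the second $\ell$-adic cohomology of the geometric generic fiber. We say that $f$ has \textbf{enough vanishing cycles} at $\ell$ if the absolute Galois group of $k(B)$ acts on $T^{\perp}$ through a finite cyclic group, and if $T$ is either unimodular or complete in the sense of (\ref{defn:complete}). These conditions persist over every finite extension of $k$. Checking them for families of quartic surfaces gives:

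\begin{introcor}\label{cor:quartic}
Let $X\subset\PP^1\times\PP^3$ be a smooth hypersurface of bidegree $(d,4)$ over $k$, with $d\geq 1$, such that $f:X\to\PP^1$ is Lefschetz. Then the cokernel of $\cl$ is $\Zl/i(f)\Zl$. Thus $\cl$ is surjective for every odd $\ell\neq p$. It is surjective for $\ell=2$ if and only if $X$ contains a curve of odd degree over $\PP^1$.
\end{introcor}

These threefolds are Calabi-Yau for $d=2$, and have Kodaira dimension $1$ for $d\geq 3$.

The surjectivity of $\cl$ is the \textbf{strong integral Tate conjecture} for one-cycles; cf.~\cite{ct,ctk}. Its target is the cohomology of $X$ itself, and so contains the finite group $H^1\bigl(k,H^3(\overline{X},\Zl(2))\bigr)$, where $\overline{X}=X_{\overline{k}}$. By \cite[Th\'eor\`eme 2.2]{ctk}, surjectivity implies that $H^3_{\mathrm{nr}}(X,\Ql/\Zl(2))$ is divisible. The closest earlier results are these:
\begin{enumerate}
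\item Parimala and Suresh \cite{ps} showed that $H^3_{\mathrm{nr}}$ vanishes for conic bundles over surfaces. Tian and Xu \cite{tx} have proved the integral Tate conjecture for one-cycles on separably rationally connected fibrations over curves.
\item Colliot-Th\'el\`ene and Scavia \cite{cts} treated certain products of a curve and a $\CH_0$-trivial surface.
\item Assuming the Tate conjecture, Schoen obtained the integral Tate conjecture for one-cycles over $\overline{k}$ \cite{schoen:int}. Under the same assumption he showed that the Abel-Jacobi map of a threefold over $\overline{k}$ is surjective for almost all $\ell$, and he removed the assumption for a special class of threefolds \cite{schoen:aj}. For recent work in this direction, cf.~Scavia-Suzuki \cite{ss}.
\end{enumerate}
In the first two items, the second cohomology of the geometric generic fiber is spanned by divisors. In our situation it need not be, and the curves that we use lie in fibers where the Picard number jumps.

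\subsection*{Curves in the fibers}
Theorem~\ref{thm:main} follows from a statement in which the remaining singular fibers can be arbitrary.

\begin{introthm}\label{thm:vertical}
Let $f:X\to B$ be a K3 fibration over $k$ with enough vanishing cycles at $\ell$. If $\alpha\in H^4(X,\Zl(2))$ restricts to zero on every closed fiber of $f$, then $\alpha$ is a $\Zl$-linear combination of classes of curves contained in smooth fibers.
\end{introthm}

A weaker hypothesis is enough for the Abel-Jacobi map.

\begin{introthm}\label{thm:aj}
Let $f:X\to\PP^1$ be a Lefschetz K3 fibration over $k$. Suppose that $H^2(\overline{X},\Ql(1))$ is spanned by divisors and that $H^3(\overline{X},\Zl)$ is torsion-free. Then the image of $\cl$ contains $H^1\bigl(k,H^3(\overline{X},\Zl(2))\bigr)$.
\end{introthm}

By duality, we have to study the classes in $H^3(X,\Ql/\Zl(1))$ that pair trivially with all curves in smooth fibers. The Tate conjecture for K3 surfaces \cite{mp} turns such a class into a cocycle for the fundamental group that is trivial at every Frobenius element. We show that this cocycle is a coboundary.

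\subsection*{Products of reflections}
An isometry whose fixed space is a line keeps a fixed line under small perturbations. So information about Frobenius elements passes to every element of the fundamental group with this property. The use of Chebotarev's theorem to find extra divisors in the fibers of a pencil goes back to Schoen \cite{schoen:int,schoen:aj}. Over $\mathbb{C}$ and with rational coefficients, there is a parallel in Schnell's theorem on tubes \cite{schnell}.

What allows us to work integrally, at a specified prime and over $k$ itself, is the choice of test elements. We take the product of the reflections in a basis of vanishing cycles and in one further vanishing cycle $\delta$. This product fixes an integral class meeting $\delta$ with multiplicity exactly $1$, so no denominators appear, even for $\ell=2$.

\subsection*{Further remarks}
We do not obtain the conjecture for all K3 fibrations. The method needs nodal fibers, and so says nothing about the product of a curve and a K3 surface of finite height. It does not treat $\ell=p$. It also produces no curves dominating $B$. For this reason the index survives in Theorem~\ref{thm:main} when $\ell=2,3$, and we make no progress on the existence of zero-cycles of degree one on K3 surfaces over global function fields.

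\subsection*{Notational conventions}
Cohomology of schemes is \'etale cohomology, and cocycles for profinite groups are continuous. We write $A=\Ql/\Zl(1)$. A sub-lattice is \textbf{primitive} if the quotient by it is torsion-free.

\section{Vanishing lattices}

\subsection{}\label{subsec:lattice}
Let $H$ be an even unimodular quadratic lattice over $\Zl$, and set $M=H\otimes\Ql/\Zl$. The pairing identifies $M$ with the Pontryagin dual of $H$. A \textbf{root} is a vector $\delta$ with $\delta^2=\pa{\delta}{\delta}=-2$. A root is not divisible by $\ell$, and it defines a reflection
\[
r_{\delta}(x)=x+\pa{x}{\delta}\delta.
\]

Fix a set $\Delta$ of roots. Let $T\subset H$ be its span, let $V=T\otimes\Ql$, and let $W$ be the group generated by the $r_{\delta}$ for $\delta\in\Delta$. Then $W$ acts trivially on $H/T$, and
\begin{equation}\label{eqn:invariants}
M^W=\{m\in M:\pa{m}{T}=0\}=\Hom(H/T,\Ql/\Zl).
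\end{equation}
We assume that $V$ is non-degenerate, and we write $v_T\in V$ for the orthogonal projection of $v\in H$.

\begin{lem}\label{lem:parity}
Let $g\in\mathrm{O}(V)$ be such that $\dim V^g=1$. Then $\dim V^{g'}=1$ for all $g'$ in a neighborhood of $g$, and the line $V^{g'}$ varies continuously with $g'$.
\end{lem}
\begin{proof}
Every isometry $g'$ satisfies $\det g'=(-1)^{\operatorname{rk}(g'-1)}$. Indeed, its eigenvalues other than $\pm1$ come in inverse pairs, and its unipotent Jordan blocks of each even size occur an even number of times. So the parity of $\operatorname{rk}(g'-1)$ is locally constant. Near $g$ this rank is at least $\dim V-1$, and therefore equal to $\dim V-1$. The kernel of a continuous family of matrices of constant rank varies continuously.
\end{proof}

\begin{lem}\label{lem:coxeter}
Suppose that $T$ is primitive. Let $\delta_1,\ldots,\delta_n\in\Delta$ be a basis of $T$, let $\delta_0\in\Delta$, and set $g=r_{\delta_0}r_{\delta_1}\cdots r_{\delta_n}$. Then $\dim V^g=1$, and there exists $v\in H^g$ with $\pa{v}{\delta_0}=1$.
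\end{lem}
\begin{proof}
Set $w=r_{\delta_1}\cdots r_{\delta_n}$. We begin with the classical computation of the variation of $w$. For $x\in H\otimes\Ql$, we have $wx-x=\sum_{i=1}^nb_i\delta_i$, where
\[
b_i=\pa{x}{\delta_i}+\sum_{j>i}b_j\pa{\delta_j}{\delta_i}.
\]
So $(b_i)$ is obtained from $(\pa{x}{\delta_i})$ by a unipotent matrix over $\Zl$. As $V$ is non-degenerate, it follows that $V^w=0$. Moreover, since $H$ is unimodular and $T$ is primitive, the map $H\to\Hom(T,\Zl)$ is surjective. Therefore $w-1$ maps $H$ onto $T$.

Choose $v\in H$ with $wv=v+\delta_0$. The equality $(wv)^2=v^2$ reads $2\pa{v}{\delta_0}-2=0$, so $\pa{v}{\delta_0}=1$. Hence $r_{\delta_0}v=v+\delta_0=wv$, which says that $gv=v$.

The vector $v_T$ is non-zero and lies in $V^g$. On the other hand, $V^g\cap\delta_0^{\perp}\subset V^w=0$. So $V^g$ is a line.
\end{proof}

The next notion is an $\ell$-adic variant of Ebeling's complete vanishing lattices \cite{ebeling}. It is only needed when $T$ is not unimodular.

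\begin{defn}\label{defn:complete}
$T$ is \textbf{complete} if it is primitive and admits an orthogonal decomposition
\[
T=U_1\oplus U_2\oplus U_3\oplus T'
\]
with the following properties. Each $U_i$ has a basis $e_i,f_i$ of isotropic vectors with $\pa{e_i}{f_i}=1$. For every $a\in T\cap U_2^{\perp}$, the set $\Delta$ contains the root
\[
\rho(a)=e_2+a-(1+a^2/2)f_2.
\]
\end{defn}

We have $\rho(e_3+f_3)-\rho(e_3)-\rho(f_3)+\rho(0)=-f_2$. So, for any sub-module $S\subset T\cap U_2^{\perp}$ containing $U_3$,
\begin{equation}\label{eqn:span}
\text{the roots $\rho(a)$, for $a\in S$, span $U_2\oplus S$.}
\end{equation}

The following is a form of Eichler's criterion, with the usual proof; cf.~\cite[\S 3]{ghs}.

\begin{lem}\label{lem:eichler}
Suppose that $T$ is complete. Let $v,v'\in H$ satisfy
\[
v'-v\in T,\qquad v'^2=v^2,\qquad \pa{v}{T}=\pa{v'}{T}=\Zl.
\]
Then $v'\in Wv$.
\end{lem}
\begin{proof}
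Set $T_1=U_2\oplus U_3\oplus T'$. For $e\in\{e_1,f_1\}$ and $a\in T_1$, consider the isometry
\[
E(e,a):x\mapsto x+\pa{x}{e}a-\pa{x}{a}e-\frac{a^2}{2}\pa{x}{e}e.
\]
The map $a\mapsto E(e,a)$ is a homomorphism. If $\delta=\rho(b)$ with $b\in U_3\oplus T'$, then $\delta+e=\rho(b+e)$ lies in $\Delta$, and a direct computation gives $E(e,\delta)=r_{\delta+e}r_{\delta}$. By (\ref{eqn:span}), such roots $\delta$ span $T_1$.

More generally, for $\lambda\in\Zl$ we have $\delta+\lambda e=\rho(b+\lambda e)\in\Delta$ and $E(e,\lambda\delta)=r_{\delta+\lambda e}r_{\delta}$. So $E(e,a)\in W$ for all $a\in T_1$.

We first move $v$ within its orbit so that $\pa{v}{T_1}=\Zl$. If this does not already hold, then $\pa{v}{e}$ is a unit for some $e\in\{e_1,f_1\}$. In that case $\pa{E(e,e_2)v}{f_2}=\pa{v}{f_2}+\pa{v}{e}$ is a unit.

Next, $T_1$ is spanned by the isotropic vectors $e_2$, $f_2$ and $e_2+b-(b^2/2)f_2$, for $b\in U_3\oplus T'$. One of them pairs with $v$ to a unit. Scaling it, we find an isotropic $a\in T_1$ with $\pa{v}{a}=\pa{v}{e_1}-1$. Then $\pa{E(f_1,a)v}{e_1}=1$.

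Treating $v'$ in the same way, we can assume that $\pa{v}{e_1}=\pa{v'}{e_1}=1$. Now $v'-v$ lies in $T_1\oplus\Zl e_1$. Let $a$ be its component in $T_1$. Then $E(e_1,a)v=v'+\beta e_1$ for some $\beta\in\Zl$, and comparing squares gives $\beta=0$.
\end{proof}

\begin{prp}\label{prp:lift}
Suppose that $T$ is complete. Let $g_0$ be an isometry of $H$ preserving $T$, and let $\xi\in H/T$ be fixed by $g_0$. Then there exist $g\in Wg_0$ and a lift $v\in H$ of $\xi$ such that $gv=v$ and $\dim V^g=1$.
\end{prp}
\begin{proof}
As the $U_i$ are unimodular, we can choose a lift $v$ that is orthogonal to $U_2\oplus U_3$ and satisfies $\pa{v}{e_1}=1$. By (\ref{lem:eichler}), applied to $v$ and $g_0v$, some element of $Wg_0$ fixes $v$. Among such elements, choose $g$ with $\dim V^g$ minimal. Note that $0\neq v_T\in V^g$.

Suppose that $\dim V^g\geq 2$. By (\ref{eqn:span}) with $S=T\cap U_2^{\perp}\cap v^{\perp}$, the elements of $\Delta$ orthogonal to $v$ span the hyperplane $v_T^{\perp}\subset V$. So one of them, say $\delta$, does not lie in $(V^g)^{\perp}=(g-1)V$.

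If $x\in V$ is fixed by $r_{\delta}g$, then $(g-1)x=\pa{x}{\delta}\delta$, and both sides must vanish. Hence $V^{r_{\delta}g}=V^g\cap\delta^{\perp}$ is strictly smaller than $V^g$. Since $r_{\delta}g$ also fixes $v$, this contradicts the choice of $g$.
\end{proof}

\section{Locally trivial cocycles}

\subsection{}\label{subsec:cocycles}
Let $\pi$ be a profinite group acting continuously on $H$ by isometries. Suppose that we are given:
\begin{itemize}
\item A dense subset $\Phi\subset\pi$.
\item A family $\mathcal{I}$ of closed sub-groups of $\pi$, stable under conjugation, such that the image of each $I\in\mathcal{I}$ in $\mathrm{O}(H)$ is $\{1,r_{\delta_I}\}$ for a root $\delta_I$.
\end{itemize}
Take $\Delta=\{\pm\delta_I:I\in\mathcal{I}\}$, so that $T$ is stable under $\pi$. We assume that $V$ is non-degenerate and that $\pi$ acts on $T^{\perp}$ through a finite group. Let $N\subset\pi$ be the closed normal sub-group generated by the members of $\mathcal{I}$. Then $M^N=M^W$.

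A cocycle $c:\pi\to M$ is \textbf{locally trivial} if $c(\varphi)\in(\varphi-1)M$ for every $\varphi\in\Phi$, and if its restriction to every $I\in\mathcal{I}$ is a coboundary. This depends only on the class of $c$ in $H^1(\pi,M)$.

\begin{lem}\label{lem:density}
Let $c$ be locally trivial, let $\gamma\in\pi$, and let $v\in H^{\gamma}$. If $v_T=0$ or $\dim V^{\gamma}=1$, then $\pa{c(\gamma)}{v}=0$.
\end{lem}
\begin{proof}
Choose $s$ with $\ell^sc(\gamma)=0$. If $\varphi\in\Phi$ is close enough to $\gamma$, then:
\begin{enumerate}
\item $c(\varphi)=c(\gamma)$, since $c$ is locally constant.
\item $\varphi$ and $\gamma$ act in the same way on $T^{\perp}$.
\item There exists $v'\in V^{\varphi}$ with $v'-v_T\in\ell^sH$.
\end{enumerate}
For the last point, take $v'=0$ if $v_T=0$, and use (\ref{lem:parity}) otherwise.

The vector $u=(v-v_T)+v'$ lies in $v+\ell^sH$ and is fixed by $\varphi$. Writing $c(\varphi)=(\varphi-1)m$, we get
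\[
\pa{c(\gamma)}{v}=\pa{c(\varphi)}{u}=\pa{m}{\varphi^{-1}u-u}=0.\qedhere
\]
\end{proof}

\begin{prp}\label{prp:geometric}
Suppose that $T$ is primitive. Then every locally trivial cocycle is cohomologous to one that vanishes on $N$.
\end{prp}
\begin{proof}
Let $c$ be locally trivial and let $I\in\mathcal{I}$. Since $c\vert_I$ is a coboundary, there exists $\lambda_I\in\Ql/\Zl$ such that, for $\sigma\in I$,
\[
c(\sigma)=\begin{cases}\lambda_I\delta_I&\text{if $\sigma$ acts as $r_{\delta_I}$,}\\ 0&\text{if $\sigma$ acts trivially.}\end{cases}
\]
Subtracting the coboundary of $m\in M$ replaces $\lambda_I$ with $\lambda_I-\pa{m}{\delta_I}$.

By Nakayama's lemma, there exist $I_1,\ldots,I_n\in\mathcal{I}$ whose roots form a basis of $T$. Every homomorphism $T\to\Ql/\Zl$ is given by pairing with an element of $M$. So we can assume that $c$ vanishes on $I_1,\ldots,I_n$.

Now let $I_0\in\mathcal{I}$ be arbitrary. For $0\leq j\leq n$, choose $\sigma_j\in I_j$ acting non-trivially on $H$, and set $\gamma=\sigma_0\sigma_1\cdots\sigma_n$. The cocycle relation gives $c(\gamma)=\lambda_{I_0}\delta_{I_0}$. By (\ref{lem:coxeter}), $\dim V^{\gamma}=1$, and there exists $v\in H^{\gamma}$ with $\pa{v}{\delta_{I_0}}=1$. Then (\ref{lem:density}) shows that
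\[
\lambda_{I_0}=\pa{c(\gamma)}{v}=0.
\]
So $c$ vanishes on every member of $\mathcal{I}$. The zero set of a cocycle is a closed sub-group, and so $c$ vanishes on $N$.
\end{proof}

\begin{thm}\label{thm:cocycle}
Suppose that $\pi$ acts on $T^{\perp}$ through a finite cyclic group $G$, and that $T$ is unimodular or complete. Then every locally trivial cocycle is a coboundary.
\end{thm}
\begin{proof}
In both cases $T$ is primitive. By (\ref{prp:geometric}), we can assume that our cocycle $c$ vanishes on $N$. As $N$ is normal, $c$ then factors through $\pi/N$ and takes values in $M^N$. By (\ref{eqn:invariants}), this module is the Pontryagin dual of $H/T$. The lattice $H/T$ is dual to $T^{\perp}$, so $\pi$ acts on it, and on $M^N$, through $G$.

We claim that
\[
\pa{c(\gamma_0)}{\xi}=0\qquad\text{for all $\gamma_0\in\pi$ and all $\xi\in(H/T)^{\gamma_0}$.}
\]
If $T$ is unimodular, then $H=T\oplus T^{\perp}$. So $\xi$ lifts to a $\gamma_0$-invariant vector in $T^{\perp}$, and (\ref{lem:density}) applies. If $T$ is complete, then (\ref{prp:lift}) gives $\gamma\in N\gamma_0$ with $\dim V^{\gamma}=1$, and a $\gamma$-invariant lift $v$ of $\xi$. By (\ref{lem:density}) again, $\pa{c(\gamma_0)}{\xi}=\pa{c(\gamma)}{v}=0$.

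By duality, the claim says that $c(\gamma_0)\in(\gamma_0-1)M^N$ for all $\gamma_0$. In particular, $c$ vanishes on the kernel of $\pi\to G$, and so is a cocycle for $G$. Taking $\gamma_0$ to be a lift of a generator of $G$, we see that $c$ is a coboundary.
\end{proof}

\section{Cohomology of K3 fibrations}

\subsection{}
Let $f:X\to B$ be a K3 fibration over $k$. Choose a non-empty affine open $U\subset B$ over which $f$ is smooth, and let $\overline{\eta}$ be a geometric generic point. Set
\[
\pi=\pi_1(U,\overline{\eta}),\qquad\overline{\pi}=\pi_1(U_{\overline{k}},\overline{\eta}),\qquad H=H^2\bigl(X_{\overline{\eta}},\Zl(1)\bigr).
\]
The intersection pairing makes $H$ an even unimodular lattice. The cohomology of a K3 surface is torsion-free and vanishes in odd degrees. Hence $H^2(X_{\overline{\eta}},A)=M$, and $H^1(X_{\overline{\eta}},A)=H^3(X_{\overline{\eta}},A)=0$.

Let $\Phi\subset\pi$ be the set of all Frobenius elements at closed points of $U$. It is dense, by Chebotarev's theorem. Let $\mathcal{I}$ be the family of all inertia sub-groups of $\pi$ at geometric points of $B$ with nodal fiber.

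\subsection{}\label{subsec:pl}
We recall the Picard-Lefschetz theory of \cite[Exp.~XV]{sga7}; it is here that we need $p$ to be odd. Let $\overline{b}$ be a geometric point with nodal fiber, and let $I$ be an inertia group at $\overline{b}$. Since $X$ is regular, the image of $I$ in $\mathrm{O}(H)$ is $\{1,r_{\delta}\}$, where the vanishing cycle $\delta$ is a root.

For $\Lambda=\Z/\ell^s$, $\Zl$ or $\Ql/\Zl$, the specialization map $H^j(X_{\overline{b}},\Lambda)\to H^j(X_{\overline{\eta}},\Lambda)$ is an isomorphism for $j\neq 2,3$, and there is an exact sequence
\[
0\to H^2\bigl(X_{\overline{b}},\Lambda(1)\bigr)\to H\otimes\Lambda\xrightarrow{\pa{\cdot}{\delta}}\Lambda\to H^3\bigl(X_{\overline{b}},\Lambda(1)\bigr)\to 0.
\]
As $\delta$ is not divisible by $\ell$, pairing with it is surjective. Therefore
\begin{equation}\label{eqn:nodal}
H^2\bigl(X_{\overline{b}},\Lambda(1)\bigr)=(H\otimes\Lambda)^I,\qquad H^3(X_{\overline{b}},\Lambda)=0.
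\end{equation}

We now have $\Delta$, $T$, $V$ and $N$ as in (\ref{subsec:cocycles}), and $T$ is the lattice of the introduction. By Deligne's theorem \cite[3.4.1]{weil2}, $\overline{\pi}$ acts semi-simply on $H\otimes\Ql$, and hence so does its normal sub-group $N$. The space of $N$-invariants is $V^{\perp}$, and the space of $N$-coinvariants is $(H\otimes\Ql)/V$. So $V\cap V^{\perp}=0$; that is, $V$ is non-degenerate.

\subsection{}
An affine curve over a finite field has $\ell$-cohomological dimension at most $2$. So the Leray spectral sequence gives an isomorphism
\begin{equation}\label{eqn:leray}
H^3(X_U,A)\xrightarrow{\ \simeq\ }H^1(U,R^2f_*A)=H^1(\pi,M).
\end{equation}
There are compatible isomorphisms after base change to a closed point of $U$, and to the fraction field of a strict henselization of $B$ at a closed point.

We will also use Poincar\'e duality over $k$. If $Y$ is a smooth $k$-variety of dimension $n$, then $H^j_c(Y,\Zl(r))$ is a finitely generated $\Zl$-module, and cup product identifies its Pontryagin dual with $H^{2n+1-j}(Y,\Ql/\Zl(n-r))$. In particular, $H^4(X,\Zl(2))$ is dual to $H^3(X,A)$, and each of its sub-modules is equal to its double annihilator.

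Our source of algebraic cycles is the following theorem of Madapusi Pera \cite[Theorem 1]{mp}. In characteristic at least $5$, it also results from the work of Nygaard-Ogus, Maulik and Charles \cite{no,maulik,charles}.

\begin{thm}\label{thm:tate}
Let $Y$ be a K3 surface over a finite field of odd characteristic different from $\ell$. Then the map $\Pic(Y)\otimes\Zl\to H^2(Y,\Zl(1))$ is surjective.
\end{thm}

The cited statement has coefficients in $\Ql$. It implies this one because, by the Kummer sequence, the cokernel is the Tate module of $\operatorname{Br}(Y)$, which is torsion-free.

\begin{prp}\label{prp:annihilator}
Let $C\subset H^4(X,\Zl(2))$ be the sub-module generated by the curves in the fibers over closed points of $U$. If $\beta\in H^3(X,A)$ annihilates $C$, then its image in $H^1(\pi,M)$ is locally trivial.
\end{prp}
\begin{proof}
Let $c$ be a cocycle representing the image. Let $b\in U$ be a closed point, and let $\iota:X_b\to X$ be the inclusion. The Gysin map
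\[
\iota_*:H^2\bigl(X_b,\Zl(1)\bigr)\to H^4\bigl(X,\Zl(2)\bigr)
\]
is dual to $\iota^*:H^3(X,A)\to H^3(X_b,A)$. By (\ref{thm:tate}), its image lies in $C$. So $\iota^*\beta=0$. If $\varphi$ is a Frobenius element at $b$, then
\[
H^3(X_b,A)=H^1(k(b),M)=M/(\varphi-1)M,
\]
and we find that $c(\varphi)\in(\varphi-1)M$.

Now let $I\in\mathcal{I}$ be an inertia group at $\overline{b}$, and let $R$ be the corresponding strict henselization of $B$, with fraction field $L$. By proper base change and (\ref{eqn:nodal}), $H^3(X_R,A)=0$. So $\beta$ maps to zero in $H^3(X_L,A)=H^1(L,M)$. The absolute Galois group of $L$ maps onto $I$, and therefore $c\vert_I$ is a coboundary.
\end{proof}

\section{The integral Tate conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:vertical}]
By hypothesis, $\alpha$ vanishes on $X\setminus X_U$. So it comes from $H^4_c(X_U,\Zl(2))$.

Let $\beta\in H^3(X,A)$ annihilate $C$. By (\ref{prp:annihilator}), (\ref{thm:cocycle}) and (\ref{eqn:leray}), the restriction of $\beta$ to $X_U$ is zero. Hence $\beta$ annihilates $\alpha$. This shows that $\alpha$ lies in the double annihilator of $C$, which is $C$.
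\end{proof}

\subsection{}\label{subsec:lefschetz}
From now on, $f$ will be Lefschetz. Write $j:U\to B$ for the inclusion. By (\ref{subsec:pl}), for each of the coefficient groups $\Lambda$ considered there, we have
\[
R^1f_*\Lambda=R^3f_*\Lambda=0,\qquad R^2f_*\Lambda(1)=j_*(H\otimes\Lambda),\qquad R^4f_*\Lambda(2)=\Lambda.
\]
Consider the degree map
\[
\deg=f_*:H^4\bigl(X,\Zl(2)\bigr)\to H^0(B,\Zl)=\Zl.
\]
It sends the class of a curve to its degree over $B$, and so carries the image of $\cl$ onto $i(f)\Zl$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For every closed point $b\in B$, we have $H^3(X_{\overline{b}},\Zl)=0$, and so
\[
H^4\bigl(X_b,\Zl(2)\bigr)=H^4\bigl(X_{\overline{b}},\Zl(2)\bigr)=\Zl.
\]
Under this identification, restriction to $X_b$ is the map $\deg$. By Theorem~\ref{thm:vertical}, the kernel of $\deg$ is therefore contained in the image of $\cl$. So $\deg$ embeds the cokernel of $\cl$ in $\Zl/i(f)\Zl$. The last assertion follows because $i(f)$ divides $24$, and equals $1$ if $f$ has a section.
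\end{proof}

\begin{lem}\label{lem:degree}
In the situation of Theorem~\ref{thm:main}, suppose that $\pi$ acts trivially on $T^{\perp}$. Then the cokernel of $\cl$ is isomorphic to $\Zl/i(f)\Zl$.
\end{lem}
\begin{proof}
We need $\deg$ to be surjective; dually, we need $f^*:H^3(B,A)\to H^3(X,A)$ to be injective. The kernel of $f^*$ is finite, since the image of $\deg$ contains $i(f)$. By the Leray spectral sequence and (\ref{subsec:lefschetz}), this kernel is a quotient of
\[
H^0(B,R^2f_*A)=M^{\pi}=\Hom(H/T,\Ql/\Zl).
\]
This group is divisible, since $T$ is primitive. So the kernel is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aj}]
If $f$ is smooth, then $R^2f_*\Zl$ is constant on $\PP^1_{\overline{k}}$, so $H^3(\overline{X},\Zl)=0$ and there is nothing to show. Otherwise, take $U$ to be the entire smooth locus of $f$. As $\PP^1_{\overline{k}}$ is simply connected, we have $N=\overline{\pi}$.

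By (\ref{subsec:lefschetz}), the Leray spectral sequence over $\overline{k}$ gives surjections
\[
H^2\bigl(\overline{X},\Zl(1)\bigr)\to H^N=T^{\perp},\qquad H^2(\overline{X},A)\to M^N,
\]
as well as an injection
\[
H^3(\overline{X},A)=H^1(\PP^1_{\overline{k}},j_*M)\hookrightarrow H^1(\overline{\pi},M).
\]
The first surjection and the hypothesis on divisors show that $\pi$ acts on $T^{\perp}$ through a finite group. Since $H^3(\overline{X},\Zl)$ is torsion-free, $H^2(\overline{X},A)$ is divisible. The second surjection and (\ref{eqn:invariants}) then show that $T$ is primitive.

Let $\beta\in H^3(X,A)$ annihilate $C$. By (\ref{prp:annihilator}) and (\ref{prp:geometric}), its image in $H^1(\overline{\pi},M)$ is zero. So $\beta$ vanishes on $\overline{X}$, and lies in $H^1(k,H^2(\overline{X},A))$. This group pairs trivially with $H^1\bigl(k,H^3(\overline{X},\Zl(2))\bigr)$, because $k$ has cohomological dimension $1$. Hence the latter group is contained in $C$.
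\end{proof}

\subsection{}\label{subsec:pencil}
For the application to quartics, we need the vanishing cycles of a complex Lefschetz pencil of quartic surfaces. By Lefschetz's theorems, they form a single monodromy orbit and span the primitive lattice
\[
T_{\Z}=h^{\perp}\simeq U_1\oplus U_2\oplus E_8(-1)^{\oplus 2}\oplus\langle-4\rangle.
\]
Here $h$ is the hyperplane class and $U_1,U_2$ are hyperbolic planes over $\Z$. In particular, every vanishing cycle $\delta$ satisfies $\pa{\delta}{T_{\Z}}=\Z$.

By the theorem of Ebeling and Beauville \cite{ebeling,beauville}, the monodromy group consists of the isometries of the K3 lattice that fix $h$ and have trivial real spinor norm, normalized to be trivial on reflections in roots. By Eichler's criterion \cite[Proposition 3.3]{ghs}, this group acts transitively on the roots $\delta\in T_{\Z}$ with $\pa{\delta}{T_{\Z}}=\Z$. So all such roots are vanishing cycles. This applies to $\rho(a)$ for every $a\in T_{\Z}\cap U_2^{\perp}$, since $\pa{\rho(a)}{f_2}=1$.

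\begin{proof}[Proof of Corollary~\ref{cor:quartic}]
The smooth Lefschetz hypersurfaces of bidegree $(d,4)$ are parameterized by an open sub-scheme $S$ of a projective space over $\Z[1/2\ell]$. In particular, $S$ is irreducible. The critical values form a divisor in $\PP^1_S$ that is finite \'etale over $S$, and the second cohomology of the fibers is tamely ramified along it. Specialization of tame fundamental groups is surjective and compatible with inertia groups \cite[Exp.~XIII]{sga1}. So, up to isometry, the triple $(H,h,\Delta)$ is the same at all geometric points of $S$.

We compute it at a complex point. Take a Lefschetz pencil of quartics that is smooth over $0$ and $\infty$, and pull it back along $z\mapsto z^d$. The result is a smooth Lefschetz hypersurface of bidegree $(d,4)$. The covering is totally ramified at a point with smooth fiber, so the monodromy group and the set of vanishing cycles are unchanged.

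The set $\Delta$ is the $\ell$-adic closure of this set of vanishing cycles. By (\ref{subsec:pencil}), we get $T=h^{\perp}$, and $\rho(a)\in\Delta$ for all $a\in T\cap U_2^{\perp}$. The lattice $E_8(-1)\otimes\Zl$ is a sum of hyperbolic planes, and so supplies $U_3$. Therefore $T$ is complete.

Returning to $X$ over $k$, the group $\pi$ acts trivially on $T^{\perp}=\Zl h$. So $f$ has enough vanishing cycles at $\ell$, and (\ref{lem:degree}) computes the cokernel of $\cl$. Finally, $i(f)$ divides $h^2=4$, and it equals $1$ exactly when $X$ contains a curve of odd degree over $\PP^1$.
\end{proof}

\begin{thebibliography}{SGA7}
\bibitem[Bea]{beauville} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986, 8--18.
\bibitem[Cha]{charles} F. Charles, \emph{The Tate conjecture for K3 surfaces over finite fields}, Invent. Math. 194 (2013).
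\bibitem[CT]{ct} J.-L. Colliot-Th\'el\`ene, \emph{Conjectures de type local-global sur l'image des groupes de Chow dans la cohomologie \'etale}, Proc. Sympos. Pure Math. 67, Amer. Math. Soc., 1999.
\bibitem[CTK]{ctk} J.-L. Colliot-Th\'el\`ene and B. Kahn, \emph{Cycles de codimension 2 et $H^3$ non ramifi\'e pour les vari\'et\'es sur les corps finis}, J. K-Theory 11 (2013).
\bibitem[CTS]{cts} J.-L. Colliot-Th\'el\`ene and F. Scavia, \emph{Sur la conjecture de Tate enti\`ere pour le produit d'une courbe et d'une surface $CH_0$-triviale sur un corps fini}, Rend. Circ. Mat. Palermo 72 (2023).
\bibitem[Del]{weil2} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Ebe]{ebeling} W. Ebeling, \emph{An arithmetic characterisation of the symmetric monodromy groups of singularities}, Invent. Math. 77 (1984).
\bibitem[GHS]{ghs} V. Gritsenko, K. Hulek and G. K. Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra 322 (2009).
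\bibitem[MP]{mp} K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).
\bibitem[Mau]{maulik} D. Maulik, \emph{Supersingular K3 surfaces for large primes}, Duke Math. J. 163 (2014).
\bibitem[NO]{no} N. Nygaard and A. Ogus, \emph{Tate's conjecture for K3 surfaces of finite height}, Ann. of Math. 122 (1985).
\bibitem[PS]{ps} R. Parimala and V. Suresh, \emph{Degree 3 cohomology of function fields of surfaces}, Int. Math. Res. Not. (2016).
\bibitem[SS]{ss} F. Scavia and F. Suzuki, \emph{Vanishing of degree 3 unramified cohomology over finite fields}, arXiv:2609.36188.
\bibitem[Schn]{schnell} C. Schnell, \emph{Primitive cohomology and the tube mapping}, Math. Z. 268 (2011).
\bibitem[Sch1]{schoen:int} C. Schoen, \emph{An integral analog of the Tate conjecture for one-dimensional cycles on varieties over finite fields}, Math. Ann. 311 (1998).
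\bibitem[Sch2]{schoen:aj} C. Schoen, \emph{On the image of the $\ell$-adic Abel-Jacobi map for a variety over the algebraic closure of a finite field}, J. Amer. Math. Soc. 12 (1999).
\bibitem[SGA1]{sga1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.
\bibitem[SGA7]{sga7} P. Deligne and N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, Springer, 1973.
\bibitem[TX]{tx} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.
\end{thebibliography}

\end{document}
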